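\documentclass[10pt,twoside,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{exa}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\slim}{s-lim}

\numberwithin{equation}{section}

\title[$N$-body operators with repulsive tails]{The completeness threshold for $N$-body Schr\"odinger operators with repulsive tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$-body Schr\"odinger operators whose interactions have any sign in a bounded region and are repulsive outside it, with a strength between $|y|^{-\nu}$ and $|y|^{-\mu}$, where $0<\mu\le\nu<2$. We prove that all these systems are asymptotically complete if and only if $\mu>\nu/(2+\nu)$. When this condition fails, three particles on a line with purely repulsive interactions can have an additional channel.
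\end{abstract}

\maketitle

\section{Introduction}

The object of this paper is the many-body Schr\"odinger operator
\begin{equation}\label{H}
H=\tfrac12p^2+\sum_{b\in\B}V_b(x^b),\qquad p=-i\nabla,
\end{equation}
on $L^2(X)$. Here $X$ is a finite dimensional Euclidean space, $\{X^b\}_{b\in\B}$ is a finite family of nonzero subspaces that span $X$, and $x^b$ is the orthogonal projection of $x$ onto $X^b$.

\begin{exa}
For $N$ particles in $\R^d$ with masses $m_i$, take $X=\{\sum m_ix_i=0\}$ with $|x|^2=\sum m_i|x_i|^2$. The set $\B$ consists of the pairs $(ij)$, and $x^{(ij)}$ is identified with a multiple of $x_i-x_j$. Fixed centers and many-particle interactions also fit into \eqref{H}.
\end{exa}

Let $\{X^a\}_{a\in\A}$ be the family of all sums of the spaces $X^b$, including $\{0\}$. We put $X_a=(X^a)^\perp$ and $x=x^a+x_a$, and write $b\le a$ if $X^b\subset X^a$. The elements of $\A$ are the cluster decompositions. The internal motion of the clusters is governed by
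\[
H^a=\tfrac12(p^a)^2+V^a,\qquad V^a=\sum_{b\le a}V_b(x^b),
\]
on $L^2(X^a)$. The letter $b$ always denotes an element of $\B$, and $\Pi^a$ is the projection onto the closed span of the eigenfunctions of $H^a$.

Asymptotic completeness is the statement that every state breaks up into bound clusters that move away from each other. It holds for general potentials that decay like $|y|^{-\mu}$ with $\mu>\sqrt3-1$, and it can fail for $\mu<1/2$. We ask how much repulsion at large distances is needed to restore it when the decay is slow.

We assume throughout that $V_b$ is real, that $V_b(1-\Delta)^{-1}$ is compact on $L^2(X^b)$, and that $V_b(y)$ is smooth for $|y|>R_0\ge1$. In that region we require, for some $0<\mu\le\nu<2$ and $c_0>0$,
\begin{itemize}
\item[{\bf(H1)}]
\[
|\partial^\alpha V_b(y)|\le C_\alpha|y|^{-\mu-|\alpha|}\qquad\text{for all }\alpha,
\]
\item[{\bf(H2)}]
\[
-y\cdot\nabla V_b(y)\ge c_0\Big(|y|^{-\nu}+\sum_{k=1}^3|y|^k|\nabla^kV_b(y)|\Big).
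\]
\end{itemize}
No sign is imposed for $|y|\le R_0$, so every subsystem may have bound states. We assume nothing about eigenvalues or resonances at thresholds.

\begin{exa}
The tails $V_b(y)=h_b(y/|y|)|y|^{-\mu_b}$, with $h_b$ smooth and positive and $0<\mu_b<2$, satisfy (H1) and (H2) with $\mu=\min\mu_b$ and $\nu=\max\mu_b$.
\end{exa}

\begin{exa}
A tail need not have a definite exponent. One can take
\[
V_b(y)=\int_{|y|}^\infty s^{-1-e(s)}\,ds,\qquad e(s)=\frac{\nu+\mu}2+\frac{\nu-\mu}2\sin\log\log s .
\]
\end{exa}

Since the forces are of long range, the free motion of the clusters has to be modified. Let $\theta$ be a smooth real function equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For $t\ge1$ set
\[
W_a(t,x)=\sum_{b\not\le a}\theta\Big(\frac{(1+\log t)|x^b|}{2R_0t}\Big)V_b(x^b).
\]
By (H1), for every $0<\mu'<\mu$,
\begin{equation}\label{W}
|\partial_x^\alpha W_a|\le C_\alpha t^{-\mu'-|\alpha|},\qquad|\partial_tW_a|\le Ct^{-1-\mu'}.
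\end{equation}
Let $u_a(t)$ be the propagator of $\frac12p_a^2+W_a(t,x_a)$ on $L^2(X_a)$, with $u_a(1)=1$. We use the following one-body result \cite[Section 3.4]{DG}. For a potential satisfying \eqref{W} there is a real function $S_a(t,\xi)$, obtained from a Hamilton--Jacobi equation, such that
\begin{equation}\label{onebody}
\omega_a=\slim_{t\to\infty}u_a(t)^*e^{-iS_a(t,p_a)}\quad\text{exists and is unitary.}
\end{equation}
If $X_a=\{0\}$ we take $S_a=0$.

Our first result is the following. Its analogue for $t\to-\infty$ is obtained by complex conjugation.

\begin{thm}\label{T1}
Assume {\bf(H1)} and {\bf(H2)} with $0<\mu\le\nu<2$ and
\begin{equation}\label{cond}
\mu>\frac{\nu}{2+\nu}.
\end{equation}
Then
\begin{itemize}
\item[(i)] for every $a\in\A$ the wave operator
\[
\Omega_a=\slim_{t\to\infty}e^{itH}\big(e^{-itH^a}\Pi^a\otimes e^{-iS_a(t,p_a)}\big)
\]
exists;
\item[(ii)] the ranges of these operators are mutually orthogonal, and
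\[
\bigoplus_{a\in\A}\Ran\Omega_a=L^2(X).
\]
\end{itemize}
\end{thm}

For short-range potentials completeness was proved by Sigal and Soffer \cite{SS1}, and later by Graf \cite{Gr} and Yafaev \cite{Y1}. Rapidly decaying, purely repulsive potentials had been treated before by Lavine \cite{La}. The range $\mu>\sqrt3-1$ is due to Enss \cite{En} for three particles and to Derezi\'nski \cite{De} in general; see also \cite{SS2} for Coulomb decay. Below $\sqrt3-1$, three-body systems have been treated under additional conditions on the potentials by Wang \cite{Wa}, G\'erard \cite{Ge} and Skibsted \cite{Sk}. Kitada \cite{Ki} considers a class of $N$-body systems with $\mu>1/2$, under an assumption on the subsystems. Theorem \ref{T1} holds for any number of particles and in any dimension. It allows $\mu$ to be arbitrarily small and the interactions to decay at different rates.

In the opposite direction, Yafaev \cite{Y2}, \cite{Y3} found three-body systems with $\mu<1/2$ that are not complete. In one of his models a distant particle presses a second one against a short-range barrier. Our second result shows that this mechanism survives a long-range repulsion between the two close particles, up to and including the case of equality in \eqref{cond}. We write $\langle x\rangle=(1+|x|^2)^{1/2}$.

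\begin{thm}\label{T2}
Let $0<\mu<1/2$ and $\nu=2\mu/(1-\mu)$. Let $H$ describe three particles of unit mass on the line with the potential
\[
\langle x_1-x_2\rangle^{-\nu}+\langle x_2-x_3\rangle^{-\nu}+\langle x_1-x_3\rangle^{-\mu}.
\]
There are a unit vector $\psi$ and a constant $C>1$ such that, for all large $t$,
\begin{equation}\label{extra}
\big\|\one(C^{-1}t^{1-\mu}\le x_2-x_1\le Ct^{1-\mu})\,e^{-itH}\psi\big\|^2\ge\tfrac12 .
\end{equation}
Consequently the conclusion of Theorem \ref{T1} fails for $H$.
\end{thm}

Hypothesis (H2) becomes weaker as $\nu$ increases, so the two theorems combine as follows.

\begin{cor}
Let $0<\mu\le\nu<2$. All systems satisfying {\bf(H1)} and {\bf(H2)} are asymptotically complete if and only if $\mu>\nu/(2+\nu)$.
\end{cor}

There is a simple heuristic reason for the threshold. A cluster feels an external force of size $t^{-1-\mu}$, which can displace its particles by $t^{1-\mu}$. At that distance its own repulsion is at least of order $t^{-(1-\mu)(1+\nu)}$, and \eqref{cond} says that this is the larger of the two forces.

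The proof of Theorem \ref{T1} starts from the convex function of Graf \cite{Gr}, in the form given to it by Derezi\'nski \cite{De}, who also introduced its dilation by a power of $t$. Bounded functions of first-order observables go back to \cite{SS1}. We add two ingredients. The first is a concave weight in time, which gives a single observable whose derivative controls both the size of a cluster and its internal repulsion. The second is a superposition of several dilates of the convex function. It makes the commutator errors small relative to the main term, and this is what allows us to reach the threshold for every $\nu<2$.

Section \ref{S2} contains the construction of the multiplier and the identity on which the estimates rest. Theorem \ref{T1} is proved in Section \ref{S3} and Theorem \ref{T2} in Section \ref{S4}.

\section{The basic identity}\label{S2}

Let $S^k$ be the class of smooth functions $A$ on $X$, possibly vector or matrix valued, such that $|\partial^\alpha(x\cdot\nabla)^lA|\le C_{\alpha,l}\langle x\rangle^k$ for all $\alpha$ and $l$. We denote by $\pi_a$ the projection onto $X_a$ and by $\nabla^a$ the gradient along $X^a$. The next lemma is a version of the construction in \cite{Gr}, \cite{De}.

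\begin{lem}\label{graf}
There are $\kappa\in(0,1)$, smooth functions $q_a\ge0$ with $\sum_aq_a=1$, and $G\in S^0$ with $\kappa\le G\le2$, such that $r=(|x|^2+G)^{1/2}$ has the following properties.
\begin{itemize}
\item[(i)] $r\nabla r=\sum_aq_ax_a$ and $D^2r\ge\kappa r^{-3}\sum_aq_a\pi_a$.
\item[(ii)] On $\supp q_a$ we have $|x^a|\le\sqrt2$ and, for $b\not\le a$, both $|x^b|\ge\kappa$ and $|x^a|\le\frac{c_0}2|x^b|$.
\end{itemize}
\end{lem}

\begin{proof}
For small $\varepsilon>0$ let $\sigma_a=\varepsilon^{\dim X_a}$. Take independent random variables $\varrho_a$ with smooth densities supported in $[\sigma_a,2\sigma_a]$. The function $\Lambda(s)=\mathbb E\max_a(s_a+\varrho_a)$ on $\R^\A$ is smooth and convex, and its derivatives of positive order are bounded. Let $G(x)$ and $q_a(x)$ be the values of $\Lambda$ and $\partial_a\Lambda$ at $s=(-|x^a|^2)_{a\in\A}$. Thus $q_a$ is the probability that the maximum is attained at $a$, and $\varepsilon^{\dim X}\le G\le2$.

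Suppose that the maximum is attained at $a$. Comparison with the zero subspace gives $|x^a|^2\le2\sigma_a$. If $b\not\le a$, comparison with $X^{a'}=X^a+X^b$ gives $|x^{a'}|^2\ge(\varepsilon^{-1}-2)\sigma_a$. Since $|x^{a'}|\le C(|x^a|+|x^b|)$, we obtain (ii) by taking $\varepsilon$ small and then $\kappa\le\varepsilon^{\dim X}$ small.

A derivative of $\Lambda$ that involves $\partial_a$ vanishes at our point $s$ when $|x^a|^2>2$. In $\partial^\alpha(x\cdot\nabla)^lG$, factors $x^a$ occur only together with such a derivative. Hence $G\in S^0$.

The formula for $r\nabla r$ is the chain rule, and the convexity of $\Lambda$ gives
\[
rD^2r+\nabla r\otimes\nabla r=\tfrac12D^2(r^2)\ge\sum_aq_a\pi_a .
\]
Moreover $r^2\ge\kappa+\sum q_a|x_a|^2$. By the Cauchy--Schwarz inequality, $\nabla r\otimes\nabla r\le(1-\kappa r^{-2})\sum q_a\pi_a$. This proves (i).
\end{proof}

From $r\nabla r=x+\frac12\nabla G$ we get
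\begin{equation}\label{classes}
\nabla r\in S^0,\qquad D^2r,\ r-x\cdot\nabla r\in S^{-1},\qquad\nabla r\cdot\nabla:S^k\to S^{k-1}.
\end{equation}
Call a function $g$ \emph{$d$-admissible} if, for every $b$, $\nabla^bg=0$ where $|x^b|<d$. For $w>0$ the function
\[
r_w(x)=w\big(r(x/w)-r(0)\big)
\]
is $\kappa w$-admissible, vanishes for $|x|<\kappa w$, and differs from $|x|$ by at most $2w$. If $g$ is $2w$-admissible, then $\nabla^ag=0$ near $\supp q_a(\cdot/w)$. Therefore
\begin{equation}\label{proj}
M=\pi_aM\pi_a\ \text{ on }\supp q_a(\cdot/w),\quad\text{if $M$ is $D^2g$ or one of its derivatives.}
\end{equation}

Let $w\ge w_*:=2R_0/\kappa$, and put
\[
v_b=-x^b\cdot\nabla V_b(x^b),\qquad F_w=-\sum_b\nabla^br_w\cdot\nabla V_b(x^b).
\]
The function $F_w$ is smooth. On $\supp q_a(\cdot/w)$ and for $b\not\le a$, Lemma \ref{graf}(ii) and (H2) give $-x_a\cdot\nabla V_b\ge v_b-|x^a||\nabla V_b|\ge v_b/2$. On the same set, $|x^b|\ge2w$ implies $b\not\le a$, and $|x|\ge2w$ implies that there is some $b\not\le a$. It follows that
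\begin{equation}\label{force}
F_w\ge\frac1{2w\,r(x/w)}\sum_{b:\,|x^b|\ge2w}v_b,\qquad F_w\ge\frac{c_0}4|x|^{-1-\nu}\one(|x|\ge2w).
\end{equation}
Everything above applies equally to $X^a$ with the family $\{b\le a\}$.

We shall compare $H$ with the Hamiltonians
\[
K_a(t)=\tfrac12p^2+V^a+W_a(t,x),\qquad t\ge1.
\]
Let $U_a(t)$ be the propagator with $U_a(1)=e^{-iH}$. For $X^a=X$ this is $e^{-itH}$. These propagators preserve $\mathcal D=\{u\in H^2(X):|x|u\in L^2\}$. Since $\|\partial_tW_a\|_\infty$ is integrable, $U_a(t)$ and $U_a(t)^*$ are bounded on $H^1$ uniformly in $t$. In particular $\||x|U_a(t)\psi\|=O(t)$ for $\psi\in\mathcal D$. We write $\D=\partial_t+i[K_a(t),\cdot\,]$.

\begin{pro}
Let $m(t,x)=w(t)g(x/w(t))$, where $g$ is real and smooth with bounded derivatives of positive order. Assume that $\nabla^bm=0$ for $|x^b|<2R_0$ whenever $b\le a$, and let $\xi=p-(\dot w/w)x$. Then, as forms on $\mathcal D$,
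\begin{align}
\D m&=\Re(\nabla m\cdot\xi)+\frac{\dot w}wm,\notag\\
\D^2m&=\xi\cdot D^2m\,\xi-\nabla m\cdot\nabla(V^a+W_a)-\tfrac14\Delta^2m+\frac{\ddot w}w(m-x\cdot\nabla m).\label{key}
\end{align}
\end{pro}

\begin{proof}
We have $\D m=\partial_tm+\Re(\nabla m\cdot p)$. The vector field $\nabla m\cdot\nabla$ commutes with the singular parts of the potentials, so
\[
\D^2m=p\cdot D^2m\,p+2\Re(\nabla\partial_tm\cdot p)+\partial_t^2m-\tfrac14\Delta^2m-\nabla m\cdot\nabla(V^a+W_a).
\]
Now insert $\partial_tm=(\dot w/w)(m-x\cdot\nabla m)$ and complete the square.
\end{proof}

A first consequence is the decay of all bound states, including those at thresholds.

\begin{pro}\label{decay}
If $\varphi$ is an eigenfunction of $H^a$, then $|x^a|^k\varphi\in L^2(X^a)$ for every $k\ge0$.
\end{pro}

\begin{proof}
Apply \eqref{key} on $X^a$, with $m=r_w$, $w\ge w_*$ constant, and no external potential. The left-hand side has expectation zero in $\varphi$. Put $n(w)=\|\one(|x^a|\ge w)\varphi\|^2$. Since $\Delta^2r_w=O(w^{-3})$, \eqref{force} gives
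\[
w^{-1-\nu}\big(n(2w)-n(4w)\big)\le Cw^{-3}n(\kappa w).
\]
Summing over the scales $2^jw$, we find $n(2w)\le Cw^{\nu-2}n(\kappa w)$. As $\nu<2$, the claim follows by iteration.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

Fix $\mu'$ with $\nu/(2+\nu)<\mu'<\min\{\mu,1/2\}$. We first pass from $H$ to the operators $K_a(t)$. The main step is then to show that a cluster with zero internal velocity has bounded size.

\subsection{Separation of the clusters}

This reduction is known, see \cite{De}, \cite{DG}, and rests on the method of Deift and Simon \cite{DS}. We include a short proof. Let
\[
O_a=\{x:x^b\ne0\text{ for all }b\not\le a\},\qquad Z_a=O_a\cap X_a.
\]
The sets $Z_a$ form a partition of $X$.

\begin{lem}\label{DSlem}
Let each of $U(t)$, $U'(t)$ be either $e^{-itH}$ or $U_a(t)$. Then $U'(t)^*h(x/t)U(t)$ has a strong limit for every $h\in C_c(O_a)$. If $U=U'$, the limit exists for every $h\in C_0(X)$.
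\end{lem}

\begin{proof}
We may assume that $h$ is real, smooth and compactly supported. The map $\mathcal J=\frac12\nabla(r^2)$ is $\kappa$-admissible and satisfies $|\mathcal J(x)-x|\le2$. Hence $g(x)=h(\varepsilon\mathcal J(x/\varepsilon))$ tends to $h$ uniformly as $\varepsilon\to0$, and it is supported in $O_a$ for small $\varepsilon$ if $h$ is. So it suffices to treat $g$.

With $d=\kappa\varepsilon/2$, Lemma \ref{graf}(i) and \eqref{proj} give $\pm D^2g\le CD^2r_d$. Apply \eqref{key} to $m=r_{dt}$. For large $t$ all terms except the first are $O(t^{-1-\mu'})$, and $\D m$ is uniformly bounded from $H^1$ to $L^2$. Therefore, with $\xi=p-x/t$,
\[
\int_{t_0}^\infty\langle\xi U\psi,D^2r_{dt}\,\xi U\psi\rangle\,dt\le C\|\psi\|_{H^1}^2,
\]
and the same holds for $U'$.

Now let $m=tg(x/t)$. For large $t$ the two Hamiltonians agree near $\supp m$. By \eqref{key}, the last estimate and the Cauchy--Schwarz inequality,
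\[
\frac d{dt}\big(U'^*mU\psi\big)=U'^*(\D m)U\psi
\]
converges in $H^{-1}$ for $\psi\in H^1$. Taking time means, we see that $U'^*g(x/t)U\psi$ converges in $H^{-1}$. It is bounded in $H^1$, so it converges in $L^2$.
\end{proof}

For $U=U'$ the limits form a $*$-representation of $C_0(X)$. It is nondegenerate because $\||x|U(t)\psi\|=O(t)$ on $\mathcal D$. Let $E$ and $E_a$ be the spectral measures on $X$ obtained in this way from $e^{-itH}$ and $U_a(t)$.

By Lemma \ref{DSlem}, the limit $\Gamma_a=\slim e^{itH}U_a(t)$ exists on $\Ran E_a(O_a)$, and the limit in the opposite order exists on $\Ran E(O_a)$. These isometries intertwine the two spectral measures and are inverse to each other. Hence
\begin{equation}\label{Gamma}
\Gamma_a:\Ran E_a(Z_a)\to\Ran E(Z_a)\quad\text{is unitary.}
\end{equation}

\subsection{An inequality for the arctangent}

Let $Y=\Re(Z\cdot p)+h$, where $Z$ is a smooth bounded real vector field and $h$ is a smooth real function. The group $e^{isY}$ acts by composition with the flow of $Z$ and multiplication by a smooth function, so it preserves $C_c^\infty$. Put $\delta=i[Y,\cdot\,]$ and $R_\tau=(Y-i\tau)^{-1}$. From $\arctan Y=\frac12\int_1^\infty(R_\tau+R_{-\tau})\,d\tau$ we see that the derivative of $\arctan Y$ in the direction of a form $N$ is
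\[
\mathcal L(N)=-\frac12\int_{|\tau|\ge1}R_\tau NR_\tau\,d\tau .
\]
We write $N[u]=\langle u,Nu\rangle$ and, for positive $N$, $\|u\|_N=N[u]^{1/2}$.

\begin{lem}\label{arctan}
Let $N\ge c>0$ be a symmetric differential operator with smooth coefficients such that $|(\delta^2N)[u]|\le\frac1{400}N[u]$ on $C_c^\infty$. Then, on the closure of $C_c^\infty$ in the norm $\|\cdot\|_N$,
\[
\|R_\tau u\|_N\le\frac2{|\tau|}\|u\|_N\quad(|\tau|\ge1),\qquad\mathcal L(N)[u]\ge\frac14N[R_1u].
\]
\end{lem}

\begin{proof}
For $u\ne0$ the positive function $f(s)=N[e^{isY}u]$ satisfies $f''\le f/400$ on $\R$. So $z=f'/f$ satisfies $z'\le\frac1{400}-z^2$. Since $z$ does not blow up in either direction, $|z|\le\frac1{20}$. Thus $\|e^{isY}u\|_N\le e^{|s|/40}\|u\|_N$, which gives the first bound. From $R_\tau=(1+i(\tau-1)R_\tau)R_1$ we also get
\[
\|R_\tau^2u\|_N\le10|\tau|^{-1}\|R_1u\|_N.
\]

Let $N''=[Y,[Y,N]]=-\delta^2N$ and $B=R_1R_{-1}=-\frac12\int_{|\tau|\ge1}R_\tau^2\,d\tau$. Expanding the commutators gives
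\begin{align*}
R_\tau^2N+NR_\tau^2-2R_\tau NR_\tau&=R_\tau^2N''R_\tau^2,\\
BN+NB&=R_1^*NR_1+R_{-1}^*NR_{-1}+BN''B.
\end{align*}
Consequently
\[
\mathcal L(N)=\tfrac12R_1^*NR_1+\tfrac12R_{-1}^*NR_{-1}+\tfrac12BN''B+\frac14\int_{|\tau|\ge1}R_\tau^2N''R_\tau^2\,d\tau .
\]
The last two terms contribute at most $\frac{2+50}{400}N[R_1u]$ in absolute value.
\end{proof}

\subsection{The size of a cluster}

Fix $a$ with $X^a\neq\{0\}$. In this subsection $x$ and $p$ stand for $x^a$ and $p^a$. The functions $r$, $q_{a'}$, $F_w$ and the projections $\pi_{a'}$ are those of the subsystem $X^a$. For a bounded function $f\ge0$ we put
\[
\Av f=\limsup_{T\to\infty}\frac1{\log T}\int_1^Tf(t)\frac{dt}t .
\]

\begin{pro}\label{main}
Let $0<\beta<\mu'$ and $\frac{1+\beta}3<\rho<1-\beta$, and let
\[
\Xi_t=\big\{2t^\rho\le|x|\le t^{\frac{1+\beta}{1+\nu}}\big\}\cup\big\{|x|\ge t^{1-\beta}\big\}.
\]
Then $\Av\|\one_{\Xi_t}U_a(t)\psi\|^2=0$ for every $\psi\in\Ran E_a(X_a)$.
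\end{pro}

We begin with the construction of the observable. Since $\beta<1/2$, we have $\beta<\rho$. Choose $\eta>0$ and an integer $J$ such that
\begin{equation}\label{eta}
2\eta<\min\{\rho-\beta,\ 3\rho-1-\beta,\ 1-\beta-\rho,\ 1-2\beta,\ \mu'-\beta\},\qquad J\eta\ge3\beta .
\end{equation}
We work with $t\ge t_0$ and a parameter $T\ge t_0$. The number $t_0$ is large, and neither $t_0$ nor any constant below depends on $T$.

Let $w(t)=t^\rho$ for $t\le T$, and continue $w$ by its tangent line for $t\ge T$. Let $s(t)=T\sigma(t/T)$, where $\sigma$ is smooth and concave, equal to the identity on $[0,1]$, and constant on $[2,\infty)$. Then $t^\rho\le w\le t$, $0\le\dot w\le w/t$ and $t_0\le s\le t$. Define
\[
w_j=(\kappa/2)^jw,\qquad m_j=r_{w_j},\qquad\phi_j=s^{\beta-j\eta},
\]
with $t_0$ so large that $w_{J+1}\ge w_*$. Our observable is
\[
Y=\sum_{j=0}^J(\phi_j\D m_j-\dot\phi_jm_j)=\Re(Z\cdot\xi)+h,
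\]
where $\xi=p-(\dot w/w)x$, $Z=\sum\phi_j\nabla m_j$ and $h=\sum(\phi_j\dot w/w-\dot\phi_j)m_j$.

We have $\D Y=\sum(\phi_j\D^2m_j-\ddot\phi_jm_j)$. So \eqref{key} gives
\begin{equation}\label{DY}
\D Y=\xi\cdot A\xi+F+M+O(t^{-1-\eta}),
\end{equation}
with
\[
A=DZ=\sum\phi_jD^2m_j,\qquad F=\sum\phi_jF_{w_j},\qquad M=-\sum\ddot\phi_jm_j.
\]
Indeed, the remainder is a function bounded by $Ct^\beta(w^{-3}+|\ddot w|+t^{-1-\mu'})$.

Both terms of $\ddot\phi_0=\beta(\beta-1)s^{\beta-2}\dot s^2+\beta s^{\beta-1}\ddot s$ are nonpositive. Hence $|\ddot\phi_j|\le Cs^{-j\eta}|\ddot\phi_0|$. Also $|\ddot\phi_0|\le Ct^{\beta-2}$, and $\ddot\phi_0$ vanishes unless $t\le2T$, in which case $w\le2t^\rho$. Therefore $M\ge\frac12|\ddot\phi_0||x|-Ct^{\beta+\rho-2}$ for large $t_0$. It follows that
\begin{equation}\label{N}
\begin{split}
N&:=\xi\cdot A\xi+F+M+t^{-1-\eta}(1+p^2)\\
&\ \ge\xi\cdot A\xi+F+\tfrac12|\ddot\phi_0||x|+\tfrac12t^{-1-\eta}(1+p^2),
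\end{split}
\end{equation}
and each term in the second line is nonnegative.

\begin{lem}\label{double}
With $\delta=i[Y,\cdot\,]$, we have
\[
|(\delta^2N)[u]|\le Ct^{-\eta}N[u],\qquad|(\delta^2p^2)[u]|\le Ct^{-\eta}(1+p^2)[u].
\]
\end{lem}

\begin{proof}
Put $y=x/w$, $\gamma=\phi_0/w$, $\lambda=s^{-\eta}$ and $e=\phi_0/t+\gamma/w$. By \eqref{eta},
\begin{equation}\label{small}
\gamma^2\lambda^{-1}\le t^{-\eta},\qquad\gamma^3\lambda^J\le t^{-1-2\eta},\qquad\gamma e^2\le Ct^{-1-2\eta}.
\end{equation}
In this proof the classes $S^k$ refer to the variable $y$, with uniform bounds. On functions $\delta$ acts as $Z\cdot\nabla$, and by \eqref{classes} it maps $S^k$ into $\gamma S^{k-1}$. Furthermore
\[
\delta\xi=-A\xi-\zeta,\qquad A\in\gamma S^{-1},\qquad\zeta=\nabla h-\tfrac i2\nabla\operatorname{div}Z\in eS^0 .
\]
Hence $\delta p=-Ap-\zeta'$ with $\zeta'\in\gamma S^0$, and $|(\delta^2p^2)[u]|\le C\gamma^2(1+p^2)[u]$. This is the second claim. We now treat the other three terms of $N$.

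\smallskip
\emph{The kinetic term.} Define the nonnegative functions $P_j$ and $\Sigma$ by
\[
P_j^2=\sum_{a'}q_{a'}(x/w_j)|\pi_{a'}\xi u|^2,\qquad\Sigma^2=\sum_{j=0}^J\lambda^jP_{j+1}^2 .
\]
The function $m_j$ is $2w_{j+1}$-admissible. So \eqref{proj} gives, for $k=0,1,2$,
\[
|(\delta^kA)\xi u|\le C(\gamma/\langle y\rangle)^{k+1}\Sigma,\qquad|\overline{\xi u}\cdot(\delta^kA)\xi u|\le C(\gamma/\langle y\rangle)^{k+1}\Sigma^2 .
\]
Expand $\delta^2(\xi\cdot A\xi)$ by the Leibniz rule, using
\[
\delta^2\xi=(A^2-\delta A)\xi+A\zeta-\delta\zeta.
\]
Up to constants and adjoints, the terms quadratic in $\xi$ have the coefficients $\delta^2A$, $A\,\delta A$ and $A^3$. The linear terms have the coefficients $(\delta A)\zeta$, $A^2\zeta$ and $A\,\delta\zeta$. The remaining term is $\bar\zeta\cdot A\zeta$. Thus
\[
|\delta^2(\xi\cdot A\xi)[u]|\le C\int\big(\gamma^3\langle y\rangle^{-3}\Sigma^2+\gamma e^2|u|^2\big).
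\]
On the other hand, Lemma \ref{graf}(i) gives
\[
\overline{\xi u}\cdot A\xi u\ge c\gamma\langle y\rangle^{-3}\sum_{j=0}^J\lambda^jP_j^2,
\]
while $P_{J+1}\le|\xi u|\le|pu|+|y||u|$. Therefore
\[
\gamma^3\langle y\rangle^{-3}\Sigma^2\le C\gamma^2\lambda^{-1}\,\overline{\xi u}\cdot A\xi u+C\gamma^3\lambda^J(|pu|^2+|u|^2).
\]
By \eqref{small} and \eqref{N}, the kinetic term contributes at most $Ct^{-\eta}N[u]$.

\smallskip
\emph{The force.} The function $\nabla^br=(x^b+\frac12\nabla^bG)/r$ vanishes for $|x^b|<\kappa$. Hence it is $O(|x^b|/r)$, and so is each of its derivatives. By (H2) and the first inequality in \eqref{force}, for $k\le2$,
\[
w^k|\nabla^kF_{w_j}|\le\frac C{w\langle y\rangle}\sum_{b\le a:\,|x^b|\ge\kappa w_j}v_b\le CF_{w_{j+1}} .
\]
So $|\delta^2F_{w_j}|\le C\gamma^2F_{w_{j+1}}$. Since $F_{w_{J+1}}\le C/w$ by (H1), we obtain
\[
|\delta^2F|\le C\gamma^2\lambda^{-1}F+C\gamma^3\lambda^J .
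\]

\smallskip
\emph{The term $M$.} Here $|\delta^2m_j|\le C\phi_0\gamma$, so $|\delta^2M|\le Ct^{2\beta-2}\le Ct^{-1-2\eta}$.

\smallskip
By \eqref{small} and \eqref{N}, the last two terms also contribute at most $Ct^{-\eta}N[u]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{main}]
Let $L\ge1$, $k\in\{0,1,-1\}$ and $f_k(z)=\arctan(z+k)$. For large $t_0$, Lemma \ref{double} shows that Lemma \ref{arctan} applies to $Y/L+k$, both with $N$ and with $1+p^2$. The formula for $\delta p$ shows that $e^{isY}$ has exponential type $O(\gamma)$ on $\mathcal D$. Thus the resolvents in $\mathcal L$ preserve $\mathcal D$, and $\D f_k(Y/L)=L^{-1}\mathcal L(\D Y)$ as forms on $\mathcal D$.

By \eqref{DY}, the form $\D Y-N$ is bounded in absolute value by $Ct^{-1-\eta}(1+p^2)$. For $\psi'\in\mathcal D$ and $u'=U_a(t)\psi'$ we conclude that
\begin{equation}\label{mono}
\frac d{dt}\langle u',f_k(Y/L)u'\rangle\ge\frac1{4L}N\big[(Y/L+k-i)^{-1}u'\big]-\frac CLt^{-1-\eta}\|\psi'\|_{H^1}^2 .
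\end{equation}

Let $\psi\in\Ran E_a(X_a)$ be a unit vector. Put $u=U_a(t)\psi$ and $\Phi(t)=\langle u,f_k(Y/L)u\rangle$. We integrate \eqref{mono} and approximate $\psi$ by $\psi'$ in $L^2$. Since $f_k$ is bounded, this gives
\[
\Phi(t_1)\le\Phi(t_2)+\varepsilon(L),\qquad t_0\le t_1\le t_2,
\]
where $\varepsilon(L)$ does not depend on $T$ and tends to zero as $L\to\infty$.

We know $\Phi$ at both ends of the time axis. First, $Y(t_0)$ is a fixed self-adjoint operator, so $\Phi(t_0)\to f_k(0)$ as $L\to\infty$. Second, the coefficients of $Y$ vanish for $|x|<\kappa w_J$, so $f_k(Y/L)$ acts as the number $f_k(0)$ on functions supported there. For fixed $T$ the radius $w_J$ grows linearly in $t$. As $\psi\in\Ran E_a(X_a)$, we have $\|\one(|x|\ge\kappa w_J)u\|\to0$. Hence $\Phi(t)\to f_k(0)$ as $t\to\infty$.

For $t\le T$ the operator $Y(t)$ does not depend on $T$; call it $Y_\infty(t)$. We have shown that
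\[
\lim_{L\to\infty}\ \sup_{t\ge t_0}\big|\langle u,f_k(Y_\infty/L)u\rangle-f_k(0)\big|=0 .
\]
The function $f_1-f_{-1}$ is even and strictly decreasing on $[0,\infty)$. So the spectral measure of $Y_\infty/L$ in the state $u(t)$ concentrates at zero, uniformly in $t$. In particular
\begin{equation}\label{tight}
\lim_{L\to\infty}\ \sup_{t\ge t_0}\big\|(Y_\infty/L-i)^{-1}u-iu\big\|=0 .
\end{equation}

Finally, for $t\le T$, \eqref{N} and \eqref{force} give
\[
N\ge ct^\beta|x|^{-1-\nu}\one(|x|\ge2t^\rho)+ct^{\beta-2}|x|\ge ct^{-1}\one_{\Xi_t}.
\]
Integrating \eqref{mono} with $k=0$ over $[t_0,T]$ and letting $T\to\infty$, we find
\[
\int_{t_0}^\infty\big\|\one_{\Xi_t}(Y_\infty/L-i)^{-1}u'\big\|^2\,\frac{dt}t<\infty .
\]
By density, $\Av\|\one_{\Xi_t}(Y_\infty/L-i)^{-1}u\|^2=0$ for every $L$. The proposition now follows from \eqref{tight}.
\end{proof}

\begin{cor}\label{size}
For $\psi\in\Ran E_a(X_a)$ and $R\ge2w_*$,
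\[
\Av\|\one(|x|\ge R)U_a(t)\psi\|^2\le CR^{\nu-2}\|\psi\|^2 .
\]
\end{cor}

\begin{proof}
Choose $\beta_*$ and $\rho_*$ with
\[
\frac\nu{2+\nu}<\beta_*<\mu',\qquad\frac13<\rho_*<\min\Big\{\frac12,\frac1{1+\nu}\Big\}.
\]
The lower bound on $\beta_*$ says that $1-\beta_*<\frac{1+\beta_*}{1+\nu}$. This is where \eqref{cond} is used. The intervals $(\frac{1+\beta}3,\frac{1+\beta}{1+\nu})$, $0<\beta\le\beta_*$, are nonempty and vary continuously with $\beta$. Hence they cover the compact interval $[\rho_*,1-\beta_*]$. Finitely many applications of Proposition \ref{main}, one of them with $\beta=\beta_*$, give
\begin{equation}\label{outer}
\Av\|\one(|x|\ge t^{\rho_*})U_a(t)\psi\|^2=0 .
\end{equation}

For the smaller scales, apply \eqref{key} to $m=r_w$ with $w\ge w_*$ constant, and integrate over $[T,2T]$. For $\psi'\in\mathcal D$, \eqref{force} yields
\[
\frac1T\int_T^{2T}\|\one(2w\le|x|\le4w)U_a(t)\psi'\|^2dt\le C\frac{w^{1+\nu}}T\|\psi'\|_{H^1}^2+Cw^{\nu-2}\|\psi'\|^2 .
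\]
We sum over $w=2^{j-1}R\le(2T)^{\rho_*}$, $j\ge0$. The first term contributes $o(1)$ as $T\to\infty$, because $\rho_*(1+\nu)<1$. Thus
\[
\Av\|\one(R\le|x|\le t^{\rho_*})U_a(t)\psi'\|^2\le CR^{\nu-2}\|\psi'\|^2.
\]
This extends to all of $L^2$ by density, and together with \eqref{outer} it proves the claim.
\end{proof}

\subsection{End of the proof}

We return to the notation $x=x^a+x_a$, and first describe the motion in $X_a$. By \eqref{W}, $u_a^*p_au_a-p_a$ converges in norm. By \eqref{onebody}, the limit of $u_a^*p_au_a$ is $\omega_ap_a\omega_a^*$. Integration in time shows that $t^{-1}u_a^*x_au_a$ has the same limit on Schwartz functions, which form a core for each linear combination of its components. Hence
\begin{equation}\label{vel}
\slim_{t\to\infty}u_a(t)^*h(x_a/t)u_a(t)=\omega_ah(p_a)\omega_a^*,\qquad h\in C_0(X_a).
\end{equation}
In particular the limit distribution of $x_a/t$ is absolutely continuous. Only (H1) has been used here.

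Let $\varphi$ be an eigenfunction of $H^a$, and put
\[
\Theta_\varphi(t)f=U_a(t)^*\big(e^{-itH^a}\varphi\otimes u_a(t)f\big).
\]
We have $|W_a(t,x)-W_a(t,x_a)|\le Ct^{-1-\mu'}|x^a|$. By Proposition \ref{decay} and Duhamel's formula, $\Theta_\varphi(t)$ converges in operator norm. Therefore
\[
\Theta_a=\slim_{t\to\infty}U_a(t)^*\big(e^{-itH^a}\Pi^a\otimes u_a(t)\big)
\]
exists and is a partial isometry. The set $X_a\setminus Z_a$ is a finite union of proper subspaces of $X_a$, so \eqref{vel} gives $\Ran\Theta_a\subset\Ran E_a(Z_a)$.

We claim that equality holds. This is clear if $X^a=\{0\}$, since $\Theta_a$ is then unitary. Otherwise, let $\psi\in\Ran E_a(Z_a)$ be orthogonal to $\Ran\Theta_a$, and put $u(t)=U_a(t)\psi$. Let $Q$ be a compact operator on $L^2(X^a)$, regarded as an operator on $L^2(X)$.

The norm convergence above implies $\Theta_\varphi(t)^*\psi\to0$ for each eigenfunction $\varphi$. Hence $Q\Pi^au(t)\to0$. For the continuous part we use the RAGE theorem \cite[Chapter 5]{CFKS} in the form
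\[
\Big\|\frac1L\int_0^Le^{isH^a}(1-\Pi^a)Q^*Q(1-\Pi^a)e^{-isH^a}\,ds\Big\|\to0,\qquad L\to\infty .
\]
By \eqref{W},
\[
\|u(t+s)-e^{-is(H^a+p_a^2/2)}u(t)\|\le Cst^{-\mu'}\|\psi\|.
\]
The quantity $\Av f$ is unchanged if $f(t)$ is replaced by its mean over $[t,t+L]$. Letting $L\to\infty$, we get $\Av\|Q(1-\Pi^a)u\|^2=0$. Thus $\Av\|Qu\|^2=0$.

Take $Q=\one(|x^a|\le R)\one(|p^a|\le R')$. The uniform $H^1$ bound and density show that $\one(|p^a|>R')u(t)\to0$ as $R'\to\infty$, uniformly in $t$. So $\Av\|\one(|x^a|\le R)u\|^2=0$ for every $R$. Corollary \ref{size} now gives $\|\psi\|^2\le CR^{\nu-2}\|\psi\|^2$ for all large $R$. Hence $\psi=0$, and the claim is proved.

By \eqref{onebody} and \eqref{Gamma}, the wave operator exists and equals $\Omega_a=\Gamma_a\Theta_a(1\otimes\omega_a)$. Its range is $\Ran E(Z_a)$. The sets $Z_a$ form a partition of $X$, so Theorem \ref{T1} follows. \qed

\section{Proof of Theorem \ref{T2}}\label{S4}

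We show that the rescaled classical motion has a sink, and then quantize a trapping region around it.

\subsection{The classical motion}

Use the orthonormal coordinates
\[
y=\frac{x_2-x_1}{\sqrt2},\qquad z=\frac{x_1+x_2-2x_3}{\sqrt6}.
\]
Then $H=\frac12(p_y^2+p_z^2)+\langle\sqrt2y\rangle^{-\nu}+I(z,y)$, where
\[
I(z,y)=\big\langle\sqrt{3/2}\,z-y/\sqrt2\big\rangle^{-\mu}+\big\langle\sqrt{3/2}\,z+y/\sqrt2\big\rangle^{-\nu}.
\]
Introduce the variables
\[
v=z/t,\qquad k=p_z,\qquad Q=t^{\mu-1}y,\qquad P=t^\mu p_y-(1-\mu)Q,
\]
and the function
\[
\mathcal U_t(v,Q)=t^{2\mu}\big(\langle\sqrt2y\rangle^{-\nu}+I(z,y)-I(z,0)\big).
\]
Since $(1-\mu)\nu=2\mu$ and $\nu>\mu$, Taylor's formula shows that
\[
\mathcal U_t(v,Q)\to A_0Q^{-\nu}+B_0v^{-1-\mu}Q,\qquad t\to\infty,
\]
for some $A_0,B_0>0$. The convergence holds with all derivatives on compact subsets of $\{v>0,\ Q>0\}$. On such sets Hamilton's equations, with a prime denoting $t\,d/dt$, read
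\begin{equation}\label{flow}
\begin{aligned}
v'&=k-v,&k'&=O(t^{-\mu}),\\
Q'&=P,&P'&=-(1-2\mu)P-\partial_Q\mathcal U_t+\mu(1-\mu)Q .
\end{aligned}
\end{equation}

For $v_0>0$ let
\[
\mathcal V(Q)=A_0Q^{-\nu}+B_0v_0^{-1-\mu}Q-\tfrac12\mu(1-\mu)Q^2 .
\]
We have $\partial_Q^2\mathcal V>0$ on an interval $(0,Q_1]$ that does not depend on $v_0$, and $\partial_Q\mathcal V\to-\infty$ as $Q\to0$. Fix $v_0$ so small that $\partial_Q\mathcal V(Q_1)>0$. Then $\mathcal V$ has a nondegenerate local minimum $Q_0$.

Since $\mu<1/2$, the point $(Q_0,0)$ is a hyperbolic sink of the planar system
\[
Q'=P,\qquad P'=-(1-2\mu)P-\partial_Q\mathcal V.
\]
So there is a positive definite quadratic form $\mathcal E$ in $(Q-Q_0,P)$ that satisfies $\mathcal E'\le-c\,\mathcal E$ for this system near the sink.

Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
g=\chi\Big(\frac{\mathcal E}{\varepsilon_1^2}\Big)\,\chi\Big(\frac{|v-v_0|}{2\varepsilon_2}\Big)\,\chi\Big(\frac{|k-v_0|}{\varepsilon_2}\Big),
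\]
where $\varepsilon_1$ is small and $\varepsilon_2$ is much smaller than $\varepsilon_1$. We differentiate along \eqref{flow}, on the support of $g$. Where the first factor varies,
\[
\mathcal E'\le-c\varepsilon_1^2+C\varepsilon_1(\varepsilon_2+o(1))<0
\]
for large $t$. Where the second factor varies, $|v-v_0|\ge|k-v_0|$, and so $|v-v_0|'\le0$. The derivative of the third factor is $O(t^{-\mu})$. Thus, for large $t$,
\begin{equation}\label{gprime}
g'\ge-Ct^{-\mu}.
\end{equation}

\subsection{The quantum motion}

Let $g^W(t)$ be the Weyl quantization of $g$, regarded as a function of $(z,y,p_z,p_y)$, and put $\hbar=t^{2\mu-1}$. In the coordinates $(v,Q)$ we have
\[
t^\mu p_y=-i\hbar\partial_Q,\qquad p_z=-it^{-2\mu}\hbar\partial_v.
\]
Hence $g^W$ and $(g')^W$ are $\hbar$-pseudodifferential operators whose symbols are bounded with all derivatives, uniformly in $t$. We use the standard calculus for this class \cite[Chapter 4]{Zw}.

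The commutator of $g^W$ with the kinetic energy is given exactly by the Poisson bracket. We split the potential into three parts.
\begin{itemize}
\item The first is $I(z,0)$, cut off in $v$ alone. It is $t^{-\mu}$ times a uniformly smooth function of $v$. Its commutator differs from the quantized Poisson bracket by $O(t^{-2-\mu})$.
\item The second is $t^{-2\mu}\mathcal U_t$, cut off in $v$ and $Q$. Here the difference is $O(t^{-2\mu}\hbar^2)=O(\hbar/t)$.
\item The rest is bounded and vanishes near the spatial support of $g$. Its commutator is $O(\hbar^\infty)$.
\end{itemize}
By \eqref{gprime} and the sharp G\aa rding inequality,
\[
\partial_tg^W+i[H,g^W]=t^{-1}(g')^W+O(\hbar/t)\ge-C\big(t^{-1-\mu}+t^{2\mu-2}\big).
\]
The right-hand side is integrable, because $\mu<1/2$.

Take $T$ large, and choose $\psi$ so that $e^{-iTH}\psi$ is an $\hbar$-coherent state centered at a point where $g=1$. The expectation of $g^W(T)$ in this state is $1+O(T^{2\mu-1})$. Therefore
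\[
\langle e^{-itH}\psi,g^W(t)e^{-itH}\psi\rangle\ge\tfrac34,\qquad t\ge T .
\]
We also have $g^W\le1+O(\hbar)$. Moreover $g^W=\one_K(Q)\,g^W\one_K(Q)+O(\hbar^\infty)$ for a suitable compact interval $K\subset(0,\infty)$. This proves \eqref{extra}.

Suppose now that the conclusion of Theorem \ref{T1} held for $H$. Then, for all large $t$, $e^{-itH}\psi$ would lie within distance $1/2$ of a fixed finite sum of states $e^{-itH^a}\varphi\otimes u_a(t)f$, with $\varphi$ an eigenfunction of $H^a$. If $y$ vanishes on $X_a$, the distribution of $y$ in such a state does not depend on $t$. Otherwise $y/t$ has an absolutely continuous limit distribution, by \eqref{vel}. In both cases the mass in the region that appears in \eqref{extra} tends to zero. This contradicts \eqref{extra}. \qed

\end{document}
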